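\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}
\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\cs{\mathop{\#}}
\def\cala{\mathcal{A}}
\def\calb{\mathcal{B}}
\def\calf{\mathcal{F}}
\def\calh{\mathcal{H}}
\def\calk{\mathcal{K}}
\def\call{\mathcal{L}}
\def\calm{\mathcal{M}}
\def\calr{\mathcal{R}}
\def\fg{\mathfrak{g}}
\def\spinc{\mathfrak{s}}
\DeclareMathOperator{\sign}{sign}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Lens spaces as a retract]{Lens spaces as a retract of the rational homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim and Livingston showed that certain lens spaces are not rationally homology cobordant to connected sums of manifolds whose first homology has prime power order. We determine exactly which connected sums of lens spaces split in this way. The answer comes from a retraction of the rational homology cobordism group $\Theta^3_\qq$ onto its lens space subgroup that never enlarges first homology. The retraction also shows that, for every $t$, the quotient of $\Theta^3_\qq$ by the manifolds whose homology involves at most $t$ primes has a summand $\zz^\infty\oplus\zz_2^\infty$ generated by manifolds that bound topological rational balls. We construct a corresponding retraction on the topological cobordism group. It accounts for every lens space except possible examples of square order that pass the Casson--Gordon signature test without bounding a smooth rational ball.
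\end{abstract}
\maketitle

\section{Introduction.}

In \cite{lisca1,lisca2}, Lisca found all relations among lens spaces in the smooth rational homology cobordism group $\Theta^3_\qq$. Here we study how the subgroup $\call$ that they generate sits in the whole group, and we decide which of its elements can be assembled from manifolds with simpler homology.

As an example, suppose that $L(30,1)$ is rationally homology cobordant to $Y_1\cs\cdots\cs Y_\ell$. We will see that $30$ must divide the order of a single group $H_1(Y_i)$, even if the cobordism is only topological.

Following Kim and Livingston \cite{kl}, say that a manifold \emph{splits} if its class is in the image of
$$\Phi\colon \oplus_p\,\Theta^3_{\zz[1/p]}\to\Theta^3_\qq .$$
Let $\widehat\Theta^3_\qq$ be the topological cobordism group, and let $\calk$ be the kernel of $\Theta^3_\qq\to\widehat\Theta^3_\qq$. The main theorem of \cite{kl} says that two families of lens spaces generate a subgroup $\zz^\infty\oplus\zz_2^\infty$ of the cokernel of $\Phi$, and that $\calk$ has infinite image in this cokernel.

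The \emph{order} of a rational homology sphere $Y$ will mean $|H_1(Y)|$. A lens space is \emph{reduced} if it does not bound a smooth rational ball and is not of the form
\begin{equation}\label{family}
\pm L(m^2k,\,mkj+1),\qquad m,k\ge2,\quad \gcd(j,m)=1 .
\end{equation}
Lisca lists the lens spaces that bound, and shows that \eqref{family} is cobordant to $\pm L(k,1)$. The space $L(k,1)$, $k\ge2$, is reduced unless $k=4$, when it bounds. Every class in $\call$ has a unique \emph{reduced form}: a connected sum of reduced lens spaces containing no pair $L\cs-L$. See \cite[Section 2]{acp} for these facts. Our main result is the following.

\begin{theorem}\label{main}
There is a homomorphism $r\colon\Theta^3_\qq\to\call$ that is the identity on $\call$ and has the following property. For every rational homology sphere $Y$, the first homology of the reduced form of $r(Y)$ embeds in $H_1(Y)$.
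\end{theorem}

Let $S$ be a set of positive integers that is closed under taking divisors. Let $\Theta_S\subset\Theta^3_\qq$ be generated by the manifolds with order in $S$, and let $\call_S$ be generated by the reduced lens spaces with order in $S$. Write $S_t$ for the set of integers with at most $t$ distinct prime factors, so that $\Theta_{S_1}$ is the image of $\Phi$. Theorem~\ref{main} gives a commutative diagram in which the inclusions provide right inverses to the vertical maps.
$$\begin{CD}
\Theta_S@>>>\Theta^3_\qq@>>>\Theta^3_\qq/\Theta_S\\
@VVV @VV{r}V @VVV\\
\call_S@>>>\call@>>>\call/\call_S
\end{CD}$$

\begin{corollary}\label{classify}
A connected sum of lens spaces lies in $\Theta_S$ if and only if every summand of its reduced form has order in $S$. The image of $\call$ in $\Theta^3_\qq/\Theta_S$ is a direct summand. It has one cyclic factor for each unoriented reduced lens space with order outside $S$; the factor is $\zz_2$ if the space is amphichiral and $\zz$ otherwise.
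\end{corollary}

In particular, a lens space splits if and only if it has prime power order, or bounds a rational ball, or has the form \eqref{family} with $k$ a prime power. The retraction also strengthens the statement of \cite{kl} about $\calk$.

\begin{theorem}\label{kernel}
For every $t\ge1$, the group $\calk$ contains a copy of $\zz^\infty\oplus\zz_2^\infty$ that maps isomorphically onto a direct summand of $\Theta^3_\qq/\Theta_{S_t}$.
\end{theorem}

For the topological category, call a reduced lens space $L$ \emph{exceptional} if its order is a square $m^2$ and its Casson--Gordon invariant $\sigma(L,x)$ is $\pm1$ for every nonzero character $x$ with $mx=0$. Let $\call'\subset\call$ be generated by the reduced lens spaces that are not exceptional. It contains every lens space of nonsquare order.

\begin{theorem}\label{top}
The group $\call'$ injects into $\widehat\Theta^3_\qq$. Theorem~\ref{main} and Corollary~\ref{classify} hold with $\widehat\Theta^3_\qq$ and $\call'$ in place of $\Theta^3_\qq$ and $\call$, using only nonexceptional reduced lens spaces.
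\end{theorem}

Thus an element of $\call'$ splits topologically only if it splits smoothly. It was conjectured in \cite{kl} that every manifold splits topologically. Theorem~\ref{top} shows that no bound on the number of primes allowed in each piece would make this true.

We do not prove that $\call'=\call$, and Theorem~\ref{top} says nothing about exceptional spaces. For odd $m$, a conjecture going back to Casson and Gordon \cite{cg} asserts that there are none. Eisermann and Lamm \cite{el} checked this for $m<5000$.

The closest earlier work is that of Aceto, Celoria and Park \cite{acp}. They proved the embedding statement of Theorem~\ref{main} for manifolds $Y$ whose class lies in $\call$, and we use their analysis of lattice embeddings. That statement concerns the total homology of a connected sum. To say something about the individual summands, one needs a homomorphism defined on all of $\Theta^3_\qq$. Aceto and Larson \cite{al} had shown that $\call$ meets the image of $\Theta^3_\zz$ trivially, which is the case $S=\{1\}$ of the first sentence of Corollary~\ref{classify}. Cha \cite[Appendix]{cha} places the splitting problem in a general framework of primary decomposition.

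\vskip.05in
\noindent{\bf Outline.} Sections~\ref{defs} and~\ref{metab} study how metabolizers behave when cobordisms are glued. Section~\ref{retract} constructs a retraction onto the span of any family of manifolds with a property we call rigidity. The applications follow.
\begin{itemize}
\item Section~\ref{lens} shows that the reduced lens spaces are smoothly rigid, proving Theorem~\ref{main} and Corollary~\ref{classify}.
\item Section~\ref{topsplit} proves Theorem~\ref{kernel}.
\item Section~\ref{topcat} proves Theorem~\ref{top}, using flat connections and a computation placed in the appendix.
\item Section~\ref{knots} gives consequences for two-bridge knots.
\end{itemize}

\section{Definitions}\label{defs}

Sections~\ref{defs}--\ref{retract} apply in either category, and $\Theta$ denotes the corresponding rational homology cobordism group. All 3--manifolds are oriented rational homology spheres. We write
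$$H(Y)=\operatorname{Hom}(H_1(Y),\qq/\zz)\cong H^2(Y)$$
for the group of characters, and $\beta$ for its nonsingular linking form. For a disjoint union we take the orthogonal sum.

A \emph{filling} of $(Y_1,\dots,Y_\ell)$ is a compact connected oriented 4--manifold $W$ with $\partial W=\bigsqcup Y_i$ and $H_2(W;\qq)=0$. Let $\calm=\calm(W)\subset\oplus H(Y_i)$ be the group of characters that extend over $W$. The \emph{support} of $x\in\calm$ is the set of $i$ with $x_i\neq0$. We use three elementary facts.
\begin{itemize}
\item Surgery on loops representing a basis of $H_1(W)/\text{torsion}$ produces a filling with $b_1=0$ and the same $\calm$. Drilling out arcs then gives a rational ball bounded by $\cs Y_i$. Hence $\calm=\calm^\perp$, by \cite{cg}, and a filling exists exactly when $\sum[Y_i]=0$.
\item A connected manifold obtained by gluing fillings along boundary components is a filling. Characters of the pieces that agree on the glued components extend to a character of the union. Both statements follow from the Mayer--Vietoris sequence.
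\item Gluing on the standard 1--handle cobordism exchanges a set of boundary components for their connected sum, or conversely, without changing $\calm$.
\end{itemize}

Write $\partial W=A\sqcup B$, where $A$ and $B$ are unions of components. Let $I_W(A)=\calm\cap H(A)$, and let $P_W(A)$ be the projection of $\calm$ to $H(A)$. Since $\calm=\calm^\perp$, we have $P_W(A)=I_W(A)^\perp\supset I_W(A)$. Set $C_W(A)=P_W(A)/I_W(A)$. Then
\begin{equation}\label{sym}
C_W(A)\cong\calm/(I_W(A)\oplus I_W(B))\cong C_W(B).
\end{equation}
If $W'$ is obtained by gluing other fillings to components of $B$, then
\begin{equation}\label{mono}
I_W(A)\subset I_{W'}(A)\subset P_{W'}(A)\subset P_W(A).
\end{equation}
The \emph{double of $W$ away from $A$} is $W\cup_B-W$; if $B$ is empty we first remove a ball. It is a filling of $(A,-A)$, with metabolizer
\begin{equation}\label{double}
\{(x,y)\in P_W(A)\times P_W(A)\ |\ x-y\in I_W(A)\}.
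\end{equation}

\section{Metabolizers for connected sums}\label{metab}

\subsection{Cores}
For each unoriented $Y$, choose a filling $W_0$ having $Y$ as a boundary component for which $|C_{W_0}(Y)|$ is least. Put $C(Y)=C_{W_0}(Y)$ and $P(Y)=P_{W_0}(Y)$. We call $C(Y)$ the \emph{core} of $Y$. It is a subquotient of $H(Y)$, so it is isomorphic to a subgroup of $H_1(Y)$. A filling $W$ is \emph{tight at $Y$} if $P_W(Y)=P(Y)$; in that case $C_W(Y)=C(Y)$.

\begin{lemma}\label{core}\
\begin{enumerate}
\item If $A$ is a union of boundary components of a filling $W$, then the core of their connected sum is isomorphic to a subquotient of $C_W(A)$.
\item Up to isomorphism, $C(Y)$ depends only on $\pm[Y]\in\Theta$.
\item A list that has a filling has one that is tight at every component. Tightness at $Y$ persists when other fillings are glued to the other components.
\end{enumerate}
\end{lemma}

\begin{proof}
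Let $Y$ be a boundary component of $W$, and glue on a cobordism $V$ from $Y$ to $Y'$. Applying \eqref{sym} and \eqref{mono} to the rest of the boundary shows that $C_{W\cup V}(Y')$ is a subquotient of $C_W(Y)$.

Now take $V$ to be the double of $W_0$ away from $Y$. By \eqref{double}, by \eqref{mono} applied to $V$, and by minimality, $W\cup V$ is tight at its new copy of $Y$. This proves (1). With the first paragraph, (1) gives (2). Persistence follows from \eqref{mono} and minimality, so we may tighten the components one at a time.
\end{proof}

\subsection{Rigid families}
Let $Y_0$ and $Y_1$ be different boundary components of a filling $W$. We say that $Y_0$ is \emph{carried by} $Y_1$ if every element of $H(Y_0)$ is the $Y_0$--coordinate of an element of $\calm$ supported on these two components.

\begin{lemma}\label{carry}
Suppose that $Y_0$ is carried by $Y_1$, and let $B$ be the rest of $\partial W$.
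\begin{enumerate}
\item An element of $\calm$ that vanishes on $Y_1$ vanishes on $Y_0$.
\item $C_W(Y_1)\cong H(Y_0)\oplus C_W(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(x,0,z)\in\calm$, pairing it with the elements $(x',y,0)\in\calm$ shows that $\beta(x,x')=0$ for all $x'$. This proves (1). The natural map $\calm\to H(Y_0)\oplus C_W(B)$ is onto, and its kernel is $I_W(Y_1)\oplus I_W(B)$. By (1), $I_W(B)=I_W(Y_0\sqcup B)$, so (2) follows from \eqref{sym}.
\end{proof}

\begin{definition}
Let $\calr$ be a family of manifolds with $H_1\ne0$ that is closed under orientation reversal. It is \emph{rigid} if, in every filling of a list of members of $\calr$, each component $R$ is carried by a component diffeomorphic to $-R$.
\end{definition}

Rigidity is a condition on members of $\calr$ alone. The next theorem shows that it also controls fillings whose other components are arbitrary.

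\begin{theorem}\label{cube}
Let $\calr$ be rigid and $R\in\calr$. In any filling $W$ of $(R,Y_1,\dots,Y_\ell)$ with $\ell\ge1$, the component $R$ is carried by some $Y_i$.
\end{theorem}

\begin{proof}
For each vertex $v$ of the cube $\{0,1\}^\ell$, let $|v|=\sum v_i$ and take a copy $W_v$ of $(-1)^{|v|}W$. Glue $W_v$ to $W_{v'}$ along $Y_i$ whenever $v$ and $v'$ differ only in the $i$th coordinate. The result is a filling of $2^\ell$ copies $R_v$ of $\pm R$. By rigidity, $R_0$ is carried by some $R_u$ with $u\neq0$. Choose $i$ with $u_i=1$.

Given $x\in H(R)$, there is a character of the glued manifold that equals $x$ on $R_0$ and vanishes on $R_v$ for $v\ne0,u$. Regard its restriction $\chi_v$ to $W_v$ as a character of $W$, and form
$$\chi=\sum_{v:\ v_i=0}(-1)^{|v|}\chi_v .$$
The vertex $u$ does not occur in this sum, so $\chi|_R=x$. For $j\neq i$, the restrictions to $Y_j$ cancel in pairs along the edges in direction $j$. Thus $R$ is carried by $Y_i$.
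\end{proof}

\section{The basic retraction}\label{retract}

A connected sum of members of $\calr$ is called \emph{reduced} if it contains no pair $R\cs-R$. Let $\langle\calr\rangle$ be the subgroup of $\Theta$ generated by $\calr$.

\begin{theorem}\label{general}
Suppose that $\calr$ is rigid.
\begin{enumerate}
\item Every class in $\langle\calr\rangle$ is represented by a unique reduced sum.
\item There is a retraction $r\colon\Theta\to\langle\calr\rangle$ such that the first homology of the reduced sum representing $r(Y)$ embeds in $H_1(Y)$.
\item If that sum has a summand $R$ of the same order as $Y$, then some list $(-R,Y,Z)$ has a filling in which $-R$ is carried by $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $R\in\calr$, write $R\prec Y$ if $|C(Y\cs-R)|<|C(Y)|$. This depends only on the class of $Y$.

\emph{Step 1: removing one summand.} Let $Z=R\cs-Y$, and take a tight filling $W$ of $(-R,Y,Z)$. By Theorem~\ref{cube}, $-R$ is carried by $Y$ or by $Z$. In the first case Lemma~\ref{carry} gives
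\begin{equation}\label{descent}
C(Y)\cong H(R)\oplus C(Y\cs-R).
\end{equation}
In the second case the two cores are interchanged. So $R\prec Y$ exactly when the first case occurs.

\emph{Step 2: if $R\prec Y_1\cs Y_2$, then $R\prec Y_1$ or $R\prec Y_2$.} Let $Y=Y_1\cs Y_2$ and take $W$ as above. Glue it along $Y$ to a tight filling $V$ of $(-Y,Y_1,Y_2)$. This gives a filling $U$ of $(-R,Y_1,Y_2,Z)$ that is tight at $Y_1$ and $Y_2$.

Choose a nonzero $x\in H(R)$ and an element $(x,y,0)\in\calm(W)$. Since $y\in P(Y)=P_V(Y)$, this character extends over $U$. It vanishes on $Z$ but not on $R$, so by Lemma~\ref{carry}(1), $-R$ is not carried by $Z$ in $U$. By Theorem~\ref{cube} it is carried by one of the $Y_i$, say $Y_1$. Hence
$$C(Y_1)\cong H(R)\oplus C_U(Y_2\sqcup Z).$$
The class of $Y_2\cs Z$ is $[R]-[Y_1]$. Lemma~\ref{core} now shows that $R\prec Y_1$.

\emph{Step 3: a reduced sum $Y=R_1\cs\cdots\cs R_\ell$ has $C(Y)=H(Y)$.} Double $W_0$ away from $Y$, and regard the result as a filling of $(R_1,\dots,R_\ell,-R_1,\dots,-R_\ell)$. Since the sum is reduced, each of the first $\ell$ components is carried by one of the last $\ell$. By Lemma~\ref{carry}(1) and \eqref{double}, $I_{W_0}(Y)=0$, which proves the claim. In particular, if $\ell\geq 1$ then $[Y]\ne0$ and $R_1\prec Y$. This proves (1).

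\emph{Step 4: the retraction.} Let $N$ be the set of classes $[Y]$ such that no $R\in\calr$ satisfies $R\prec Y$. It contains $0$ and is closed under negation. By Step 2 it is a subgroup, and by Step 3 it meets $\langle\calr\rangle$ trivially. Repeated use of \eqref{descent} writes any class as
$$[Y]=[R_1]+\dots+[R_\ell]+[Y'],\qquad [Y']\in N,\qquad C(Y)\cong\oplus_iH(R_i)\oplus C(Y').$$
Thus $\Theta=\langle\calr\rangle\oplus N$. Let $r$ be the projection to the first factor. The reduced sum for $r(Y)$ is obtained from $\cs R_i$ by deleting cancelling pairs, which proves (2). Under the hypothesis of (3), the list $R_1,\dots,R_\ell$ consists of $R$ alone. So $R\prec Y$, and Step 1 supplies the filling.
\end{proof}

\section{Lens space examples}\label{lens}

We orient $L(n,q)$ as $n/q$--surgery on the unknot. The first lemma holds in both categories.

\begin{lemma}\label{pairing}
Let $W$ fill the nontrivial lens spaces $L_1,\dots,L_\ell$. Suppose that for each $i$ there are an index $j(i)\ne i$ and an element of $\calm$ supported on $\{i,j(i)\}$ whose $i$th coordinate generates $H(L_i)$. Then $L_i$ is carried by $L_{j(i)}$, and the elements of $\calm$ supported on $\{i,j(i)\}$ form the graph of an isomorphism.
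\end{lemma}

\begin{proof}
The first claim is clear. Put $j=j(i)$ and apply Lemma~\ref{carry}(1) twice. The given element is nonzero on $L_j$, and hence on $L_{j(j)}$. So $j(j)=i$. The elements supported on $\{i,j\}$ therefore project onto both factors, and Lemma~\ref{carry}(1) makes both projections injective.
\end{proof}

We work in the smooth category until Section~\ref{topcat}.

\begin{lemma}\label{aniso}
If a reduced lens space $L$ is a boundary component of a filling $W$, then $I_W(L)=0$.
\end{lemma}

\begin{proof}
Let $X_\pm$ be the negative definite linear plumbing bounded by $\pm L$. By \cite[Proposition 3.3 and Lemma 3.4]{acp}, in any embedding of $H_2(X_+)\oplus H_2(X_-)$ into the standard negative definite lattice of the same rank, each summand is the orthogonal complement of the other. In particular, each summand is primitive.

Let $V$ be the double of $W$ away from $L$, and put $X=X_+\cup V\cup X_-$. By Donaldson's theorem \cite{don}, $H_2(X)/\text{torsion}$ is standard. If $I_W(L)\ne0$, then by \eqref{double} some character of $\partial X_+$ fails to extend over $V$. So some nonzero $\gamma\in H_1(\partial X_+)$ bounds in $V$. A class in $H_2(X_+,\partial X_+)$ with boundary $\gamma$ closes up in $X$. Modulo torsion, the resulting class lies in $H_2(X_+)\otimes\qq$ but not in $H_2(X_+)$. This contradicts primitivity.
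\end{proof}

We need two facts about $d$--invariants from \cite{os}. First, they are additive and vanish on Spin$^c$--structures that extend over a rational ball. So for any filling of $(Y_1,\dots,Y_\ell)$ there are Spin$^c$--structures $\spinc_i$ with
\begin{equation}\label{dzero}
\textstyle\sum_i d(Y_i,\spinc_i+x_i)=0\qquad\text{for all }x\in\calm .
\end{equation}
Second, for an affine labelling of Spin$^c$--structures by $\zz_n$,
\begin{equation}\label{recursion}
d(L(n,q),i)=\frac{(2i+1-n-q)^2-nq}{4nq}-d(L(q,n),i),\qquad 0\le i<n+q,
\end{equation}
where $0<q<n$, and $n$ and $i$ are reduced modulo $q$ in the last term. It follows that $d(L(n,q),i+q)-d(L(n,q),i)=(2i+1-n)/n$ for $0\le i<n$. Multiplying by $z^{i+q}$ and summing gives
\begin{equation}\label{fourier}
\sum_{i\in\zz_n} d(L(n,q),i)\,z^i=\frac{-2z^q}{(1-z)(1-z^q)}\qquad(z^n=1,\ z\ne1).
\end{equation}

\begin{theorem}\label{rigid}
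The reduced lens spaces form a smoothly rigid family.
\end{theorem}

\begin{proof}
Let $W$ fill reduced lens spaces $L_1,\dots,L_\ell$. Expand each term of \eqref{dzero} in the functions $e_g(x)=\exp(2\pi\sqrt{-1}\,\beta(g,x))$, for $g\in H(L_i)$. By \eqref{fourier}, every $g\ne0$ has a nonzero coefficient. Two functions $e_g$ and $e_{g'}$ agree on $\calm$ exactly when $g-g'\in\calm^\perp=\calm$.

Let $g$ generate $H(L_i)$. By Lemma~\ref{aniso}, the restriction of $e_g$ to $\calm$ is nontrivial and differs from those of the other functions belonging to $L_i$. Distinct characters of $\calm$ are linearly independent. So there are $j\ne i$ and $g'\in H(L_j)$ with $g-g'\in\calm$, and Lemma~\ref{pairing} applies.

Write $L_i=L(n,q)$ and $-L_j=L(n,q')$. Restrict \eqref{dzero} to the graph given by that lemma. The $d$--invariants of these two spaces then agree, up to an additive constant, under an affine bijection of $\zz_n$. By \eqref{fourier} there are a unit $u$ and an element $e$ of $\zz_n$ with
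$$(1-z)(1-z^q)=z^e(1-z^u)(1-z^{uq'})\quad\text{in }\zz[z]/(z^n-1).$$
No terms cancel on either side. Hence $\{0,1+q\}=\{e,e+u+uq'\}$ and $\{1,q\}=\{e+u,e+uq'\}$. The first equality gives $e=0$ or $e=-u-uq'$, and the second then gives $\{1,q\}=\pm\{u,uq'\}$. Thus $q'\equiv q^{\pm1}\pmod n$, and $L_i\cong-L_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{classify}]
The reduced lens spaces generate $\call$, so Theorem~\ref{main} follows from Theorems~\ref{general} and~\ref{rigid}. Since $S$ is closed under divisors, $r(\Theta_S)\subset\call_S\subset\Theta_S$. Hence $r$ induces a left inverse to $\call/\call_S\to\Theta^3_\qq/\Theta_S$. The structure of $\call/\call_S$ is given by the uniqueness of reduced forms.
\end{proof}

\section{Topologically split examples}\label{topsplit}

Let $w(Y)=\max d(Y,\cdot)-\min d(Y,\cdot)$, and note that $w(-Y)=w(Y)$.

\begin{lemma}\label{width}
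If $L$ is a summand of the reduced form of $r(Y)$ and has the same order as $Y$, then $w(L)=w(Y)$.
\end{lemma}

\begin{proof}
Take the filling from Theorem~\ref{general}(3). For each $x\in H(L)$ choose $(x,f(x),0)\in\calm$. By Lemma~\ref{carry}(1), $f$ is injective, and hence bijective. By \eqref{dzero}, the $d$--invariants of $L$ and $Y$ agree under this bijection up to a constant.
\end{proof}

Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil. It is topologically slice \cite{fq}, and it has genus one and $\tau=1$ \cite{hedden}. Consequently $V_0(D)=1$ and $V_i(D)=0$ for $i>0$; see \cite{hw}. The formula of Ni and Wu \cite[Proposition 1.6]{nw} becomes
\begin{equation}\label{niwu}
d(S^3_{n/q}(D),i)=d(L(n,q),i)-\begin{cases}2&0\le i<q,\\0&q\le i<n.\end{cases}
\end{equation}

\subsection{Infinite order examples}
The manifold $S^3_n(D)$ is topologically homology cobordant to $L(n,1)$. Suppose that $n\ge9$. The function $d(L(n,1),i)=((2i-n)^2-n)/4n$ has a negative minimum, and it attains its maximum $(n-1)/4\ge2$ only at $i=0$. So \eqref{niwu} lowers the maximum and leaves the minimum unchanged:
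\begin{equation}\label{w1}
w(S^3_n(D))<w(L(n,1)).
\end{equation}

\subsection{Order two examples}
Tie $D$ into one component of the Hopf link and its mirror image $\bar D$ into the other. Let $Y_a$ be surgery on this link with framings $a$ and $-a$, respectively. Manifolds of this kind were used by Hedden, Kim and Livingston \cite{hkl}; the estimate below needs less than their computation.

Since $D$ is reversible, mirroring the link and exchanging its components shows that $Y_a$ is amphichiral. The link is topologically concordant to the Hopf link, so $Y_a$ is topologically homology cobordant to the amphichiral lens space $L(a^2+1,a)$. For $a\geq 2$ this lens space is reduced. Indeed, its order is not a square, and in \eqref{family} the congruence $q^2\equiv-1$ would force $mk$ to divide $2$.

\begin{lemma}\label{w2}
If $a\ge8$ is even, then $w(Y_a)<w(L(a^2+1,a))$.
\end{lemma}

\begin{proof}
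Both manifolds are amphichiral, so it suffices to compare the maxima of $d$. For $b\geq 2$ and $n=ab+1$, formula \eqref{recursion} reads
\begin{equation}\label{twostep}
d(L(n,b),i)=\frac{(2i+1-n-b)^2}{4nb}-\frac{(2j-b)^2}{4b},
\end{equation}
where $j$ is the remainder of $i$ modulo $b$. Taking $b=a$ and $i=a/2$ gives
$$\max d(L(a^2+1,a))\ge\frac{a^3}{4(a^2+1)}>\frac a4-\frac1{4a}.$$

Now put $b=a-4$ and $n=ab+1$. Changing one negative crossing unknots $\bar D$. Attach a $(-1)$--framed 2--handle to $Y_a$ along a circle that surrounds this crossing and links $\bar D$ twice. Blowing down turns $\bar D$ into a meridian of $D$ with framing $-b$. We have thus built a cobordism from $Y_a$ to $Y'=S^3_{n/b}(D)$.

The core of the handle, capped off rationally, has square
$$-1+\frac{4a}{a^2+1}=-\frac n{a^2+1}<0 .$$
Every Spin$^c$--structure on $Y_a$ extends over the cobordism, and we may change the value of $c_1$ on this class by any even integer. Choose that value in $[-1,1]$, so that $c_1^2\ge-(a^2+1)/n$. The inequality for negative definite cobordisms \cite[Theorem 9.6]{os} says that $d$ increases by at least $(c_1^2+1)/4\ge-a/n$. Therefore $\max d(Y_a)<\max d(Y')+1/b$.

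In \eqref{twostep}, the quantity $|2i+1-n-b|$ is at most $(a-1)b$ for $b\le i<n$, and at most $(a+1)b$ for $0\le i<b$. By \eqref{niwu}, $\max d(Y')<(a-1)^2/4a$. Hence, for $a\ge8$,
$$\max d(Y_a)<\frac a4-\frac12+\frac1{4a}+\frac1{a-4}<\frac a4-\frac1{4a}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernel}]
Consider the spaces $L(n,1)$ with $n\ge10$ even, and the spaces $L(a^2+1,a)$ with $a\ge8$ even. Keep those whose orders lie outside $S_t$. Both families remain infinite; for the second, apply the Chinese remainder theorem to $t+1$ primes congruent to $1$ modulo $4$. The chosen spaces are reduced and have distinct orders. They generate a summand $G\cong\zz^\infty\oplus\zz_2^\infty$ of $\call$. Let $\pi\colon\call\to G$ be the projection that kills the other reduced lens spaces. Then $\pi r$ vanishes on $\Theta_{S_t}$.

Define a homomorphism $\iota\colon G\to\calk$ by
$$\iota L(n,1)=[L(n,1)]-[S^3_n(D)],\qquad \iota L(a^2+1,a)=[L(a^2+1,a)]-[Y_a].$$
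By Theorem~\ref{main}, Lemma~\ref{width}, \eqref{w1} and Lemma~\ref{w2}, the map $\pi r\iota$ sends each generator to itself plus a combination of generators of smaller order. It is therefore an automorphism of $G$, and the theorem follows.
\end{proof}

\section{Topological cobordisms}\label{topcat}

In this section fillings are topological. We first constrain their metabolizers and then deduce rigidity.

\subsection{Signatures}
For a character $x$ of a lens space $L$, let $\sigma(L,x)$ be the Casson--Gordon invariant \cite{cg}, or equivalently the Atiyah--Patodi--Singer invariant \cite{aps}. With $H(L(n,q))$ suitably identified with $\zz_n$, and a suitable choice of overall sign,
$$\sigma(L(n,q),x)=\frac2n\sum_{h=1}^{n-1}\cot\frac{\pi h}n\,\cot\frac{\pi qh}n\,\sin^2\frac{\pi xh}n .$$
Thus $\sigma(L,0)=0$ and $\sigma(-L,x)=-\sigma(L,x)$. Taking Fourier transforms,
\begin{equation}\label{sigmaF}
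\sum_{x\in\zz_n}\sigma(L(n,q),x)\,z^x=\frac{(1+z)(1+z^q)}{(1-z)(1-z^q)}\qquad(z^n=1,\ z\ne1).
\end{equation}
If a character $\chi$ of a smooth 4--manifold restricts to $x_i$ on its boundary components $L_i$, then the twisted and untwisted signatures differ by $\sum\sigma(L_i,x_i)$, up to a universal sign \cite{aps}.

Call a nonzero $x\in\calm$ \emph{indecomposable} if it is not the sum of two nonzero elements of $\calm$ with disjoint supports.

\begin{theorem}\label{flat}
Let $W$ be a topological filling of lens spaces $L_1,\dots,L_\ell$. Let $x\in\calm$ be indecomposable with support of size $s$, and put $\Sigma=\sum\sigma(L_i,x_i)$. Then either $s=1$ and $\Sigma=\pm1$, or $s=2$ and $\Sigma=0$.
\end{theorem}

Bounds of this type for smooth manifolds were proved by Fintushel--Stern, Mati\'c and Ruberman \cite{fs2,matic,rub}; see \cite{mukawa} for the treatment of 2--torsion. We follow their method of counting reducible connections on an orbifold \cite{fs1}. To make $W$ smooth we must add a simply connected summand, and we modify the anti-self-duality equation to cancel its effect. This is analogous to the reduced counts of curves on K3 surfaces \cite{bl}, and the use of an isotropic section was suggested by \cite{bj}. For slices, Fredholm theory and transversality we refer to \cite{dk,fs1}.

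\begin{proof}
\emph{Step 1: the index.} We may assume that $b_1(W)=0$ and $x_1\neq0$. By \cite[Section 8.6]{fq}, there is a closed simply connected 4--manifold $Z$ such that $W\cs Z$ is smoothable. Cone off the boundary components to get a closed smooth orbifold $X$, and give it a metric. Put $b^\pm=b^\pm(Z)=b^\pm(X)$.

Let $\chi$ be a character of $W$ extending $x$, regarded as a flat line bundle on $X$. Let $h^1$ and $h^\pm$ be the complex dimensions of its spaces of harmonic 1--forms and of harmonic self-dual and anti-self-dual 2--forms. There is no cohomology in degree $0$ or $4$. The Euler characteristic of $W$ is $2-\ell$, and each cone with $x_i=0$ contributes $1$. So
$$h^++h^--2h^1=2-s+b^++b^-,\qquad h^+-h^-=b^+-b^-+\varepsilon\Sigma,$$
with $\varepsilon=\pm1$. Hence
\begin{equation}\label{index}
h^1-h^\pm+b^\pm=\tfrac12(s-2\mp\varepsilon\Sigma).
\end{equation}
It suffices to show that neither of these integers is positive, since then $s+|\Sigma|$ is even and at most $2$. Reversing orientation if necessary, suppose that $\mu=h^1-h^++b^+>0$.

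\emph{Step 2: flat connections.} Let $E=\chi\oplus\cc$, and let $\fg$ be its bundle of traceless skew-hermitian endomorphisms. Let $\cala$ be the space of $L^2_7$ unitary connections on $E$ that induce the given flat connection on $\det E$. Since $x_1\ne0$, an $L^2_8$ gauge transformation of determinant one is diagonal at the first cone point. Let $\calb$ be the quotient of $\cala$ by the transformations that equal $1$ there.

This is a Hilbert manifold, with an action of the circle $T$ of diagonal matrices modulo $\pm1$. The fixed points are the connections that preserve a splitting $E=\lambda_1\oplus\lambda_2$, and the action is free elsewhere. We order the summands so that $\lambda_2$ has trivial isotropy at the first cone point.

The set $\calf\subset\calb$ of flat connections is compact. At a flat fixed point, $\lambda_2$ is a character of $W$ whose restriction to each $L_i$ is $0$ or $x_i$, and whose restriction to $L_1$ is $0$. Since $x$ is indecomposable, $\lambda_2$ is trivial on every $L_i$. The set of flat fixed points is nonempty, and it is finite because $H_1(W)$ is finite.

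\emph{Step 3: the modified equation.} Let $U\subset X$ be the simply connected open set given by the punctured copy of $Z$. Then $H^2_c(U;\rr)\cong H^2(X;\rr)$. Choose a $b^+$--dimensional space $\calh$ of closed 2--forms, compactly supported in $U$, with
$$\textstyle\int\eta\wedge\eta\ge\kappa\|\eta\|^2\qquad(\eta\in\calh)$$
for some $\kappa>0$. Unlabelled norms are $L^2$ norms. Choose a compact connected smooth domain $K\subset U$ containing the supports in its interior, and a point $p\in K$.

Fix a small $\epsilon>0$. For $A$ near $\calf$, choose linear maps $\xi\mapsto\xi_A$ from $\fg_p$ to sections of $\fg$. We require that they be smooth and gauge equivariant in $A$, and that
$$\xi_A(p)=\xi,\qquad |d_A\xi_A|\le\epsilon|\xi|\ \text{ on }K .$$
On a small slice about a flat connection $A_0$, we can use the $A_0$--parallel extension over $U$, multiplied by a cutoff equal to $1$ on $K$. The conditions are convex, so an invariant partition of unity on a neighborhood of $\calf$ combines these choices. Near each flat fixed point we use only the choice centered there.

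For $v=\sum\eta_j\otimes\xi_j\in\calh\otimes\fg_p$, put $\Psi_A(v)=\sum\eta_j\,(\xi_j)_A$. Consider the equation
\begin{equation}\label{asd}
F_A^+=\Psi_A(v)^+ .
\end{equation}
We claim that, if $\epsilon$ and the neighborhood of $\calf$ are small, its solutions are exactly the pairs with $A$ flat and $v=0$.

Write $F=F_A$. When $\|F\|_{C^0}$ is small, $\fg|_K$ has an orthonormal frame whose connection form $\alpha$ satisfies $\|\alpha\|_{C^0}=O(\|F\|_{C^0})$. To see this, cover $K$ by finitely many small balls in $U$. Transport a frame at $p$ along fixed paths in $U$ to their centers, and then radially. The resulting connection forms are $O(\|F\|_{C^0})$. The transition functions are holonomies of loops that bound discs of uniformly bounded area, because $U$ is simply connected. So they differ from the identity by $O(\|F\|_{C^0})$, and their derivatives obey the same bound by the transformation rule for connection forms. Average the frames with a partition of unity and orthonormalize.

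Let $\omega=\Psi_A(v)$. Let $\omega_0$ be the closed form $\sum\eta_j\xi_j$, with the $\xi_j$ extended as constants in this frame, so that $\|\omega_0\|=\|v\|$. Write $Q(\phi,\psi)=\int\langle\phi\wedge\psi\rangle$. Since $F=d\alpha+\alpha\wedge\alpha$ on $K$, Stokes' theorem gives
$$|Q(F,\omega_0)|=O(\|F\|_{C^0}^2\|v\|).$$
Sobolev embedding and interpolation give $\|F\|_{C^0}^2=O(\|F\|\,\|F\|_{L^2_6})$, and the last factor tends to zero near $\calf$. The constants are uniform over finitely many slices covering $\calf$. So, for any $0<\delta<1$, we can arrange that
$$\|\omega-\omega_0\|\le\delta\|v\|,\qquad|Q(F,\omega_0)|\le\delta\|F\|\,\|v\| .$$

The bundle $E$ admits a flat connection, so $Q(F,F)=0$ by Chern--Weil theory. For a solution of \eqref{asd} this gives $\|F\|=\sqrt2\,\|\omega^+\|\le3\|v\|$. Moreover $F-\omega$ is anti-self-dual, so
$$0\ge Q(F-\omega,F-\omega)=Q(\omega,\omega)-2Q(F,\omega)\ge(\kappa-15\delta)\|v\|^2 .$$
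If $\delta<\kappa/15$, then $v=0$ and hence $F=0$. This proves the claim.

\emph{Step 4: the moduli space.} Equation \eqref{asd} is a $T$--equivariant Fredholm section over the space of pairs $([A],v)$, and its zero set is compact. At a flat fixed point we have $\fg=\rr\oplus\lambda$, where $\lambda=\lambda_1\lambda_2^{-1}$ and $T$ acts on $\lambda$ with weight one. The derivative is
$$(\alpha,v)\mapsto d_A^+\alpha-\Psi_A(v)^+,\qquad \alpha\in\ker d_A^* .$$
On the $\rr$ summand it is an isomorphism, because $b_1(X)=0$ and $\calh$ represents a maximal positive subspace. On the $\lambda$ summand it is complex linear. Its complex index there is $\mu$, since $\lambda$ restricts to $x$ on the boundary and so \eqref{index} applies to it.

Near each flat fixed point, add a small finite rank complex linear map on the $\lambda$ summand that makes the derivative onto, multiplied by an invariant cutoff. This does not change the section on the fixed locus. The nearby zeros now form a ball in $\cc^\mu$ with the standard circle action. The action is free at all other zeros, so a further small equivariant perturbation, supported away from the fixed locus, makes the section transverse. Fredholm maps are locally proper, so the zero set remains compact when these perturbations are small and supported near $\calf$.

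Remove the balls and divide by $T$. We obtain a compact $(2\mu-1)$--manifold $M$ with a circle bundle. Its boundary is a nonempty union of copies of $\cc P^{\mu-1}$, on each of which the bundle is the Hopf bundle.

\emph{Step 5: orientations.} The determinant line of our section is that of $d_A^*\oplus d_A^+$, tensored with lines oriented by fixed orientations of $\calh$ and $T$ and by the Lie bracket on $\fg_p$. A splitting $E=\lambda_1\oplus\lambda_2$ orients this line over the contractible space $\cala$: at a split connection, use a fixed orientation for the $\rr$ summand and the complex orientation for the $\lambda$ summand.

On a closed smooth 4--manifold, Donaldson proved that two splittings of a $U(2)$--bundle give the same orientation whenever $c_1(\lambda_2)-c_1(\lambda_2')$ is torsion \cite[Proposition 3.25 and Corollary 3.27]{don}. We apply this to two splittings on $X$ coming from flat fixed points, in arbitrary gauges.

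Both $\lambda_2$ and $\lambda_2'$ have trivial isotropy at every cone point. After a homotopy, the two splittings therefore agree near the cone points, and we choose split connections that agree there. Replace each cone by a linear plumbing with the same boundary. The bundle $\lambda_1$ extends over it, since restriction is onto in second cohomology, and we extend $\lambda_2$ trivially. This gives two splittings of one bundle on a closed manifold, with $c_1(\lambda_2)$ and $c_1(\lambda_2')$ torsion. The straight path between the two connections is constant and split on the region that was replaced. By excision \cite[Section 7.1]{dk}, the sign comparing the two orientations is the same on $X$ as on the closed manifold, so it is $+1$.

Comparing a splitting with its gauge transforms shows that the orientation descends to $\calb$. Comparing different fixed points then shows that $M$ is oriented, and that its boundary components all have the complex orientation or all have the opposite one. So the $(\mu-1)$st power of the Chern class of the circle bundle evaluates nontrivially on $\partial M$. This is impossible for a class defined on $M$.
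\end{proof}

\subsection{Topological rigidity}

\begin{proof}[Proof of Theorem~\ref{top}]
It suffices to show that the nonexceptional reduced lens spaces are topologically rigid. Theorem~\ref{general} then gives the injectivity and the retraction, and the proof of Corollary~\ref{classify} is unchanged. Let $W$ fill such spaces $L_1,\dots,L_\ell$.

We first show that $I=I_W(L)$ is zero for each $L=L_i$. Suppose that it has order $m>1$. Since $I\subset I^\perp$, the order of $L$ is $n=m^2k$ for some $k$, and $I=mk\zz_n$ and $I^\perp=m\zz_n$. Consider the double of $W$ away from $L$, with metabolizer \eqref{double}. The element $(x,0)$ is indecomposable for nonzero $x\in I$. The element $(x,y)$ is indecomposable for $x,y\in I^\perp\setminus I$ with $x-y\in I$. By Theorem~\ref{flat}, $\sigma(L,x)=\pm1$ in the first case and $\sigma(L,x)=\sigma(L,y)$ in the second. If $k=1$, then $L$ is exceptional. If $k\ge2$, then $L$ has the form \eqref{family}, by Lemma~\ref{arith} in the appendix. Both are excluded.

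It follows that $\calm$ projects onto each $H(L_i)$. Among the elements whose $i$th coordinate is a generator, choose one of minimal support. It is indecomposable, and its support is not a single index. By Theorem~\ref{flat} its support is a pair $\{i,j\}$. Lemma~\ref{pairing} now applies. Each nonzero element of the resulting graph is indecomposable, so the signature functions of $L_i=L(n,q)$ and $-L_j=L(n,q')$ correspond under an automorphism of $\zz_n$.

That signatures determine lens spaces is classical \cite{ab}, and in this dimension the argument is short. By \eqref{sigmaF}, there is a unit $u$ such that, with $(a,b)=(1,q)$ and $(c,d)=(u,uq')$,
$$(z^a+z^b)(1+z^{c+d})=(z^c+z^d)(1+z^{a+b})\quad\text{in }\zz[z]/(z^n-1).$$
If $\{a,b\}$ and $\{c,d\}$ are disjoint, then $\{a,b\}=\{a+b+c,\,a+b+d\}$, so $\{c,d\}=\{-a,-b\}$. Otherwise we may suppose by symmetry that $a=c$. Cancelling terms leaves $\{b,2a+d\}=\{d,2a+b\}$, so $b=d$ or $n=2$. In every case $q'\equiv q^{\pm1}\pmod n$. Thus $L_i\cong-L_j$.
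\end{proof}

\section{Knot concordance}\label{knots}

Two-fold branched covers take smooth or locally flat concordances to rational homology cobordisms in the same category.

\begin{corollary}
The two-bridge knots generate a direct summand of the smooth concordance group.
\end{corollary}

\begin{proof}
By \cite[Proposition 2.7]{acp}, taking branched covers identifies this subgroup with the subgroup of $\call$ generated by lens spaces of odd order. The branched cover of any knot has odd order, so by Theorem~\ref{main} its image under $r$ lies in that subgroup. This gives a retraction.
\end{proof}

\begin{corollary}
Let $K$ be a two-bridge knot whose branched cover $L$ is reduced. If $K$ is smoothly concordant to $K_1\cs\cdots\cs K_\ell$, then $\det K$ divides some $\det K_i$. If $L$ is not exceptional, the same holds for topological concordance.
\end{corollary}

\begin{proof}
Let $Y_i$ be the branched cover of $K_i$. Since $[L]=\sum r(Y_i)$, the space $L$ occurs in the reduced form of some $r(Y_i)$. Now apply Theorem~\ref{main} or Theorem~\ref{top}.
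\end{proof}

For example, the knot $10_5$ has branched cover $L(33,13)$. It is shown in \cite{kl} that $10_5$ is not smoothly concordant to a sum of knots realizing the two factors of its Alexander polynomial. Such knots would have determinants $3$ and $11$, so there is no topological concordance either.

\appendix
\section{Lens spaces with periodic signatures}

\begin{lemma}\label{arith}
Let $n=m^2k$ with $m,k\ge2$, and write $\sigma(x)=\sigma(L(n,q),x)$. Suppose that for $y\in\zz_{mk}$:
\begin{itemize}
\item $\sigma(my)=\pm1$ if $k\mid y$ and $y\ne0$;
\item $\sigma(my)$ depends only on $y$ modulo $k$ if $k\nmid y$.
\end{itemize}
Then $L(n,q)$ has the form \eqref{family}.
\end{lemma}

\begin{proof}
By \eqref{sigmaF}, in $\qq[z]/(z^n-1)$ we have
$$(1-z)(1-z^q)\sum_x\sigma(x)z^x=(1+z)(1+z^q)-\frac4n\sum_xz^x .$$
Multiply by $(1+z+\dots+z^{m-1})(1+z^q+\dots+z^{(m-1)q})$ and keep the terms whose exponents are divisible by $m$. With $\zeta=z^m$, the result is
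\begin{equation}\label{count}
(1-\zeta)(1-\zeta^q)\sum_y\sigma(my)\zeta^y=(1+\zeta)(1+\zeta^q)+4\sum_yN(y)\zeta^y-\frac4k\sum_y\zeta^y .
\end{equation}
Here $y$ runs over $\zz_{mk}$, and $N(y)$ counts the integers $0<b<m$ with $\lceil qb/m\rceil\equiv y\pmod{mk}$.

Define $f^\pm(y)=\sigma(my)$ for nonzero multiples $y$ of $k$. Put $f^\pm(0)=\pm1$, and put $f^\pm(y)=0$ for $k\nmid y$. By \eqref{count} and the second hypothesis, the function
$$c(y)=4N(y)-f^-(y)-f^-(y-q-1)+f^+(y-1)+f^+(y-q)$$
depends only on $y$ modulo $k$. Its sum over $\zz_{mk}$ is $4(m-1)+4$, so its sum over the residues modulo $k$ is $4$.

Each of the last four terms of $c$ is $\pm1$ on one residue class and zero elsewhere. The classes are those of $0$, $q+1$, $1$ and $q$, respectively. Each class has $m$ elements while $\sum N=m-1$, so $N$ vanishes somewhere in each class. Hence the value of $c$ on a class is at most the number of terms supported there. Since the total is $4$, equality holds for every class. Therefore
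\begin{equation}\label{signs}
4N(y)=\sum(1-e),
\end{equation}
where $e$ runs over the values at $y$ of the terms supported on the class of $y$.

Since $q$ is a unit modulo $k\ge2$, neither of the first two terms shares a class with either of the last two. By \eqref{signs}, a term that is alone in its class equals $1$ throughout it, and two terms that share a class are equal. Put $u=q+1$ and $v=q-1$. We conclude:
\begin{itemize}
\item if $k\nmid u$, then $f^-=-1$ on all multiples of $k$; if $k\mid u$, then $f^-$ has period $u$;
\item if $k\nmid v$, then $f^+=1$ on all multiples of $k$; if $k\mid v$, then $f^+$ has period $v$.
\end{itemize}
Suppose that $u$ and $v$ are both nonzero in $\zz_{mk}$. The first statement shows that $\sigma(my)=-1$ for some nonzero multiple $y$ of $k$, and the second shows the same for the value $1$. So $k$ divides both $u$ and $v$, with $\sigma(mu)=-1$ and $\sigma(mv)=1$. But then
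$$f^+(u+v)=f^+(u)=-1,\qquad f^-(u+v)=f^-(v)=1,$$
contradicting $f^+\ge f^-$.

Thus $q\equiv\pm1\pmod{mk}$. Reversing orientation if necessary, write $q=mkj+1$. Then $\lceil qb/m\rceil=kjb+1$ for $0<b<m$. At $y=1$ both terms in \eqref{signs} have $e=f^+(0)=1$, so $N(1)=0$. Hence $m\nmid jb$ for $0<b<m$; that is, $\gcd(j,m)=1$.
\end{proof}

\end{document}
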